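\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BM}{\overline{H}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Elliptic characteristics and almost periodicity]{Elliptic closed characteristics and almost periodicity of symplectic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a star-shaped hypersurface in $\R^{2n}$ with finitely many closed characteristics, one of which is elliptic and has no resonance with nonnegative coefficients. No convexity is assumed, and the other characteristics may be degenerate. We prove that its filtered symplectic homology and cohomology, defined by generating functions, are one-dimensional at every action level. They contain classes of large action which are invertible up to a small loss of action. It follows that every ball of radius $\rho$ in the hypersurface meets its own image whenever the linearized flow along that one characteristic returns to within a constant times $\rho^2$ of the identity. The Reeb flow also has Irie's strong closing property, and it is $C^\infty$-rigid if the rotation numbers are exponentially Liouville.
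\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M\subset\R^{2n}$, $n\ge2$, be a smooth hypersurface which meets each ray from the origin once and transversally, with contact form $\alpha=\frac12(y\,dx-x\,dy)|_M$. We call a function $S$ on $\R^{2n}$ \emph{conical} if it is smooth away from the origin and $S(\lambda z)=\lambda^2S(z)$ for $\lambda>0$. Let $H$ be the conical function with $M=H^{-1}(1)$. The flow $\varphi^t$ of $\dot x=\partial_yH$, $\dot y=-\partial_xH$ restricts to the Reeb flow on $M$.

\emph{Throughout the paper we assume that $M$ carries only finitely many simple closed characteristics.} Such flows are called Reeb pseudo-rotations. Examples are the irrational ellipsoids and Katok's ergodic perturbations of them~\cite{Ka}. We denote the periods by $a_1,\dots,a_r$ and set
$$
a_0:=\min\{a_1,\dots,a_r\},\qquad \Sigma:=a_1\Z\cup\dots\cup a_r\Z .
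$$

In Section~\ref{sec:G} we associate to $M$ graded vector spaces $G(t)$, $t\in\R$, with continuation maps $G(t)\to G(t')$ for $t\le t'$ and associative products
$$
G(s)\otimes G(t)\longrightarrow G(s+t).
$$
For $0\le t<a_0$ the space $G(t)$ is spanned by the unit.

\begin{remark}
The space $G(t)$ is the generating function counterpart of the Floer homology of $tH$. It plays the role of truncated symplectic homology for $t>0$ and of truncated symplectic cohomology for $t<0$. The map $G(-s)\to G(t)$ corresponds to the one whose cone is identified with truncated Rabinowitz Floer homology by Cieliebak, Frauenfelder and Oancea~\cite{CFO}. This dictionary serves only as a guide. Our statements and proofs concern $G$ and use no Floer theory.
\end{remark}

If the Reeb flow is periodic then, under an index assumption, Rabinowitz Floer homology contains an invertible element whose action is the period~\cite{Ue}. We show that an approximate version of this holds for pseudo-rotations, given a condition on the linearized flow along a single orbit.

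Let $\gamma$ be a simple closed characteristic whose Floquet multipliers lie on the unit circle and are not roots of unity. Its \emph{rotation numbers} $\theta_1,\dots,\theta_{n-1}\in(0,1)$ are defined by writing the Krein-positive multipliers as $e^{2\pi i\theta_j}$. The Conley--Zehnder indices of the iterates are then
\begin{equation}\label{eq:CZ}
\mu(\gamma^k)=n-1+d(k),\qquad d(k):=2k\ell+2\sum_j\lfloor k\theta_j\rfloor,\qquad k\in\Z\setminus\{0\},
\end{equation}
for some $\ell\in\Z$, see~\cite{Lo} or~\cite[\S2.1]{CGG3}.

\begin{definition}
The orbit $\gamma$ is \emph{definite} if $\sum_j m_j\theta_j\notin\Z$ for all integers $m_j\ge0$ which are not all zero.
\end{definition}

Resonances with mixed signs, such as $\theta_1=\theta_2$, are allowed. In statements~\ref{thm:rank}--\ref{cor:closing} we assume that \emph{$M$ carries a definite closed characteristic $\gamma$}. We denote its period by $a$ and set
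$$
\delta_k:=\max_j\,\operatorname{dist}(k\theta_j,\Z),\qquad k\in\Z .
$$
For each $\delta>0$ the set $\{k:\delta_k<\delta\}$ has bounded gaps.

\begin{theorem}\label{thm:rank}
With coefficients in $\Q$, or in $\F_p$ for any sufficiently large prime $p$, we have $\dim G(t)=1$ for all $t\in\R$.
\end{theorem}

The next theorem is our main result.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, with rational coefficients, the product
$$
G(ka+\eps)\otimes G(-ka+\eps)\longrightarrow G(2\eps)=\Q\cdot 1
$$
is an isomorphism for all $k\in\Z$ and all $\eps$ with $C\delta_k\le\eps<a_0/2$.
\end{theorem}

Thus there is a class of action close to $ka$ which is invertible up to a loss $2C\delta_k$ of action. Although the hypothesis on $\gamma$ involves one orbit only, the theorem constrains the flow at every point of $M$.

\begin{corollary}[Uniform recurrence]\label{cor:rec}
There is a constant $C'$ such that for every $k\in\Z$ and every $z\in M$ there exists $z'\in M$ with
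$$
|z'-z|\le C'\sqrt{\delta_k},\qquad |\varphi^{ka}(z')-z|\le C'\sqrt{\delta_k}.
$$
\end{corollary}

\begin{corollary}\label{cor:rigid}
\begin{itemize}
\item[(a)] Let $f:M\to\mathbb C$ be continuous and not identically zero, with $f\circ\varphi^t=e^{2\pi i\omega t}f$. Then $a\omega\in\Z+\Z\theta_1+\dots+\Z\theta_{n-1}$.
\item[(b)] If $k_i\to\infty$ and $k_i^{-1}\log\delta_{k_i}\to-\infty$, then $\varphi^{k_ia}|_M\to\id$ in the $C^\infty$-topology. In particular the flow is not topologically mixing.
\end{itemize}
\end{corollary}

\begin{proof}
(a) Apply Corollary~\ref{cor:rec} at a point where $f\ne0$. It gives $e^{2\pi i\omega ka}\to1$ as $\delta_k\to0$. Hence $k\mapsto e^{2\pi i\omega ka}$ extends to a character of the closure of $\Z\theta$ in $(\R/\Z)^{n-1}$, and from there to the whole torus.

(b) Corollary~\ref{cor:rec} gives $\sup_{z\in M}|\varphi^{ka}(z)-z|\le C'(1+\operatorname{Lip}\varphi^{ka})\sqrt{\delta_k}$. Each $C^l$-norm of $\varphi^t|_M$ grows at most exponentially in $t$. So the left hand side decays faster than any exponential along $k_i$, and the claim follows by interpolation.
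\end{proof}

\begin{corollary}[Strong closing property]\label{cor:closing}
Let $f:M\to[0,\infty)$ be smooth and not identically zero. Then for some $s\in[0,1]$ the contact form $(1+sf)\alpha$ has a closed Reeb orbit which meets the support of $f$.
\end{corollary}

\begin{remark}
Every dynamically convex pseudo-rotation has a definite orbit. Indeed, the proof of~\cite[Theorem~D]{CGG3} produces for each $\eta>0$ a simple irrationally elliptic orbit $\gamma$ and an integer $k$ such that $\mu(\gamma^k)$ exceeds the mean index of $\gamma^k$ by more than $n-1-\eta$. By~\eqref{eq:CZ} this means $\sum_j\{k\theta_j\}<\eta/2$, where $\{\cdot\}$ is the fractional part. One orbit occurs for arbitrarily small $\eta$. It is definite, since a relation with $m_j\ge0$ would make $\sum_jm_j\{k\theta_j\}$ a positive integer.
\end{remark}

\begin{remark}
\c{C}ineli, Ginzburg and G\"urel proved that the filtered symplectic homology of a pseudo-rotation has bounded dimension~\cite{CGG2}, and that it is one-dimensional if the flow is dynamically convex~\cite{CGG1}. Theorem~\ref{thm:rank} replaces this index condition on all orbits by a condition on one orbit.

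Theorem~\ref{thm:main} and Corollary~\ref{cor:rigid}(b) are Reeb analogues of the rigidity theorems of Bramham~\cite{Bra} and Ginzburg--G\"urel~\cite{GG} for Hamiltonian pseudo-rotations. On a closed manifold the Floer homology of every iterate contains the unit of quantum homology, which is invertible. Here no such class is given, because the unit dies in $G(t)$ for large $t$.

The strong closing property was introduced by Irie~\cite{Ir}, who had established it in dimension three. In higher dimensions it was proved for ellipsoids~\cite{CDPT} and for contact forms which are well approximated by periodic ones~\cite{CT}. The idea of deducing it from spectral rigidity is due to \c{C}ineli and Seyfaddini~\cite{CS}, in the Hamiltonian setting.
\end{remark}

\begin{remark}
The hypothesis on $\gamma$ is a real limitation. We could not prove that every pseudo-rotation has a definite orbit, or even an elliptic one, and we do not prove the $n$-or-infinity conjecture of~\cite{CGG1}.
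\end{remark}

Section~\ref{sec:G} constructs the groups $G(t)$ and shows that their dimension is bounded. Section~\ref{sec:smith} collects what we need from Smith theory. Section~\ref{sec:prep} contains the new step, a product of cycles through $\gamma$ which starts at negative action and ends at positive action. In Section~\ref{sec:proof} we prove the two theorems and Corollaries~\ref{cor:rec} and~\ref{cor:closing}.

\section{Symplectic homology via generating functions}\label{sec:G}

The constructions of this section follow Chaperon~\cite{Ch}, Givental~\cite{Gi}, Th\'eret~\cite{Th} and Allais~\cite{Al}. We give proofs since we have no circle symmetry and need a specific form of the product.

\subsection{Conventions}
Coefficients lie in a field unless stated otherwise. For a closed subset $Z$ of an oriented vector space $E$ we write
$$
\BM_i(Z)=H^{\dim E-i}(E,E\setminus Z)
$$
for Borel--Moore homology. It is covariant for proper maps and restricts to open subsets.

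Let $F:E\to\R$ be continuous, let $Q$ be a nondegenerate quadratic form of index $i$ on a space $W$, and let $N\subset W$ be an $i$-dimensional subspace with $Q|_N\le0$. Then
\begin{equation}\label{eq:stab}
\{F\le0\}\times N\hookrightarrow\{F+Q\le0\}\quad\text{induces an isomorphism on }\BM .
\end{equation}
To see this, write $Q=|w^+|^2-|w^-|^2$. The subspace $N$ is a graph over $W^-$ and can be deformed to $W^-$ through subspaces on which $Q\le 0$. Shrinking $w^+$ retracts the right hand side properly onto $\{F\le|w^-|^2\}$. The complement of $\{F\le0\}\times W^-$ in this set is a product with $[0,\infty)$, so its Borel--Moore homology vanishes.

\subsection{Words}
A {\bf letter} is a conical function $S$ with $\|d^2S\|<\frac12$ away from the origin. It generates the map $\sigma_S:(x,y)\mapsto(X,Y)$ given by
$$
X=x+\partial_YS(x,Y),\qquad y=Y+\partial_xS(x,Y).
$$
If a path $\sigma_{S_s}$ is generated by conical Hamiltonians $K_s$, then the Hamilton--Jacobi equation reads
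\begin{equation}\label{eq:HJ}
\partial_sS_s(x,Y)=K_s(X,Y).
\end{equation}
There is $\tau_0>0$ such that for $|\tau|<\tau_0$ the map $\varphi^\tau$ is generated by a letter $S_\tau$. By~\eqref{eq:HJ}, $S_\tau$ is strictly increasing in $\tau$ away from the origin.

A {\bf word} of length $m$ is a sequence $w=(S^1,\dots,S^m)$ of letters. It generates $\Phi_w:=\sigma_{S^m}\circ\dots\circ\sigma_{S^1}$. On $E_w:=(\R^{2n})^m$, with coordinates $v_j=(x_j,y_j)$, $j\in\Z/m$, set
$$
F_w(v):=\sum_j\Big(\langle y_j,x_{j+1}-x_j\rangle-S^j(v_j)\Big).
$$
A point $v$ is critical iff the points $z_j:=(x_j,y_{j-1})$ satisfy $z_{j+1}=\sigma_{S^j}(z_j)$. So critical points correspond to fixed points $z_1$ of $\Phi_w$. They have value $0$ by homogeneity. For $z_1\ne0$ the function $F_w$ is smooth near $v$, and its Hessian has nullity $\dim\ker(d\Phi_w(z_1)-\id)$. We call $w$ {\bf regular} if $\Phi_w$ has no nonzero fixed point. Define
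$$
Z_w:=\{F_w\le0\},\qquad G_i(w):=\BM_{i+n(m+1)}(Z_w).
$$
Let $L_w$ be the intersection of $Z_w$ with the unit sphere. For $m\ge2$ the first part of $F_w$ takes the values $\pm\frac12$ on the unit sphere and the second part is bounded by $\frac14$. So $L_w$ and its complement are nonempty. For regular $w$ the set $L_w$ is a compact $C^1$-manifold with boundary, and $\BM_i(Z_w)=\widetilde H_{i-1}(L_w)$.

If $w\le w'$ letter by letter, then $Z_w\subset Z_{w'}$. This defines the {\bf continuation map} $G(w)\to G(w')$.

\begin{lemma}\label{lem:inv}
\begin{itemize}
\item[(a)] A smooth path of regular words induces an isomorphism between the groups at its ends, composed of continuation isomorphisms and their inverses. For an increasing path it is the continuation map.
\item[(b)] Inserting the letter $0$ into a word does not change $G$, compatibly with continuation maps.
\end{itemize}
\end{lemma}

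\begin{proof}
(a) Along a path of regular words, $0$ remains a regular value on the unit sphere. So for an increasing path the inclusions of the sets $L_w$ are homotopy equivalences. Two nearby words $w,w'$ on an arbitrary path are both joined, by increasing segments of regular words, to the word obtained from $w$ by adding $\eta|v_j|^2$ to each letter, for small $\eta>0$.

(b) A zero letter with variables $(\hat x,\hat y)$ after the $j$-th letter adds to $F_w$ the form $-\langle\hat y-y_j,\hat x-x_{j+1}\rangle$ of index $n$. Apply~\eqref{eq:stab}.
\end{proof}

\subsection{Products}
Let $w,w'$ have lengths $m,m'$. Let $w''$ be obtained by inserting $(0,w')$ after the $j$-th letter of $w$. Define the {\bf insertion map} $\iota:E_w\oplus E_{w'}\to E_{w''}$ by
$$
\iota(v,v'):=\big(v_1,\dots,v_j,\ (x_{j+1},y'_{m'}),\ v'_1,\dots,v'_{m'},\ v_{j+1},\dots,v_m\big).
$$
If $(\hat x,\hat y)$ are the variables of the zero letter, then
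\begin{equation}\label{eq:ins}
F_{w''}=F_w+F_{w'}-\langle y_j-y'_{m'},x_{j+1}-x'_1\rangle-\langle\hat y-y_j,\hat x-x'_1\rangle .
\end{equation}
The last two terms cancel on the image of $\iota$. Hence $\iota(Z_w\times Z_{w'})\subset Z_{w''}$. If $v,v'$ are critical points with $z_{j+1}=z'_1$, then $\iota(v,v')$ is the critical point given by the concatenated orbit.

For $j=m$ we write $w\cdot w':=(w,0,w')$. The cross product followed by $\iota_*$ defines the {\bf product} $G_i(w)\otimes G_{i'}(w')\to G_{i+i'}(w\cdot w')$. Let $1\in G_0((0))$ be the fundamental class of $Z_{(0)}=\R^{2n}$.

\begin{lemma}\label{lem:prod}
The product commutes with continuation maps and is associative. Multiplication by $1$, on either side, is an isomorphism.
\end{lemma}

\begin{proof}
The first claim holds because $\iota$ does not depend on the letters.

Consider three words, with first $x$-variables $x,x',x''$ and last $y$-variables $y,y',y''$. Give the two zero letters the values
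$$
\big(x,\ (1-s)y'+sy''\big),\qquad \big((1-s)x+sx',\ y''\big),\qquad s\in[0,1].
$$
This is a path of linear embeddings joining those of the two bracketings. The pullback of $F$ is affine in $s$, and at both ends it is the sum of the three functions. So it is constant, which proves associativity.

Suppose one of the two words in~\eqref{eq:ins} is $(0)$. Then the four differences in~\eqref{eq:ins}, together with the variables of the other word, are linear coordinates. The last two terms form a nondegenerate form of index $2n$ on $\R^{4n}$, and the image of $\iota$ corresponds to a null subspace of dimension $2n$. Apply~\eqref{eq:stab}.
\end{proof}

\subsection{Flow words}
A {\bf flow word} of time $t$ is a word $(S_{\tau_1},\dots,S_{\tau_m})$ with $\sum\tau_j=t$. It is regular iff $t\notin\Sigma$. Whenever we form products of flow words we take them of odd length. The product then has odd length too.

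\begin{lemma}\label{lem:flow}
\begin{itemize}
\item[(a)] Up to isomorphism, the groups, continuation maps and products associated to flow words depend only on the times. We denote the groups by $G(t)$. They are finite dimensional, and $G(t)\to G(t')$ is an isomorphism if $(t,t']\cap\Sigma=\emptyset$.
\item[(b)] We have $\dim G(t)=1$ for $|t|<a_0$. For $0\le t<a_0$ the generator is the image of $1$ and has degree $0$.
\item[(c)] Let $0\le\eta<a_0$. Left or right multiplication by a nonzero element of $G(\eta)$ agrees with the continuation map $G(t)\to G(t+\eta)$, up to an isomorphism of the target.
\item[(d)] There is $C_0$ such that $G(t)\to G(t+C_0)$ vanishes for all $t\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Along an increasing segment $w^s$ of flow words, $Z_{w^0}$ is the intersection of the $Z_{w^s}$, $s>0$. If these words are regular, then $G(w^0)=\varprojlim G(w^s)\cong G(w^s)$. We may therefore increase all times slightly and assume that all words involved are regular. Flow words of given length and time form a convex set in the parameters $\tau_j$. So the claim follows from Lemmas~\ref{lem:inv} and~\ref{lem:prod}. To lengthen the factors of a product, multiply by $1$ on the far left or the far right.

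(b) The set $Z_{(S_\tau)}$ is $\R^{2n}$ for $\tau\ge0$ and $\{0\}$ for $\tau<0$.

(c) Deform the word of time $\eta$ to one with all $\tau_j\ge0$. The given element becomes a multiple of the continuation of $1\cdots1\in G((0,\dots,0))$. Now apply Lemma~\ref{lem:prod}.

(d) Fix $0<\tau<\tau_0$ and a small $\kappa>0$ with $S_\tau\ge\kappa|\cdot|^2$. The quadratic form of the zero word of length $m$ has eigenvalues $\pm\sin(\pi j/m)$. So for large odd $m$ the quadratic form of the word $(\kappa|\cdot|^2,\dots,\kappa|\cdot|^2)$ has more than $n(m+1)$ nonpositive eigenvalues, and the group $G_0$ of this word vanishes. Hence $1\cdots1$ maps to zero in $G((S_\tau,\dots,S_\tau))$. By Lemma~\ref{lem:prod} we can take $C_0=m\tau$.
\end{proof}

We set $b(t):=\dim G(t)$. The next statement is the counterpart of a theorem of~\cite{CGG2}. The local bound in its proof is the argument of Gromoll and Meyer~\cite{GM}.

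\begin{proposition}\label{prop:bounded}
For each coefficient field the function $b$ is bounded on $\R$.
\end{proposition}

\begin{proof}
An interval of length $C_0$ contains a bounded number of points of $\Sigma$. By Lemma~\ref{lem:flow}(d) it therefore suffices to bound the dimension of the kernel of $G(t-\eta)\to G(t+\eta)$ uniformly in $t\in\Sigma\setminus\{0\}$, where $\eta$ is small depending on $t$.

For each commensurability class of periods fix a number $0<\tau<\tau_0$ which divides all periods $a_i$ in that class. Given $t$, use the number $\tau$ of its class, put $m=|t|/\tau$, and consider the words $w_s=(S_{s/m},\dots,S_{s/m})$ for $s$ near $t$. The equation $F_{w_s}(v)=0$ defines a $C^1$-function $s=\mathcal T(v)$ on an open subset of the unit sphere, where the sets $L_{w_s}$ are its sublevel sets. Its critical set at level $t$ consists of one circle for each $i$ with $t\in a_i\Z$, and $\mathcal T$ is smooth near these circles. The group $H_*(L_{w_{t+\eta}},L_{w_{t-\eta}})$ is the direct sum of their local homologies, which we now bound.

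Let $t=ka_i$. Let $N_i$ be a common multiple of the orders of those multipliers of the $i$-th orbit which are roots of unity. Write $k=qk_0$ with $q>0$ and $|k_0|=\gcd(k,N_i)$. The group $\Z/q$ acts by cyclic shifts, preserves $\mathcal T$ and fixes the critical circle pointwise. On the fixed sphere, $\mathcal T$ is $q$ times the corresponding function for the time $k_0a_i$. The nullities at the times $ka_i$ and $k_0a_i$ agree, so the Hessian is nondegenerate in the directions normal to the fixed sphere. By symmetry, the normal derivatives vanish along the fixed sphere.

The Morse lemma with parameters thus writes $\mathcal T$ near the circle as its restriction to the fixed sphere plus a nondegenerate quadratic form on the normal bundle. By the Thom isomorphism, the local homology is a shift of the local homology at time $k_0a_i$, with coefficients in one of the two sign systems on the circle. These are finitely many groups, each of finite dimension.
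\end{proof}

\section{Smith theory}\label{sec:smith}

In this section and the next, $p$ is an odd prime, $\Gamma=\Z/p$, and coefficients lie in $\F_p$. We use the following classical facts~\cite[Ch.~VII, \S1]{Bre}. Let $X$ be a $\Gamma$-manifold, or a pair consisting of a representation and an invariant open subset, with finite dimensional cohomology. Then
$$
\dim H^*(X^\Gamma)\le\dim H^*(X).
$$
If equality holds we call $X$ {\bf maximal}. In that case the map $H^*_\Gamma(X)\to H^*(X)$ from Borel cohomology is surjective, and the restriction $H^*_\Gamma(X)\to H^*_\Gamma(X^\Gamma)$ is injective.

A closed invariant subset $Z$ of a representation $E$ is called maximal if the pair $(E,E\setminus Z)$ is. An {\bf equivariant lift} of a class in $\BM(Z)$ is a preimage in $H^*_\Gamma(E,E\setminus Z)$.

\begin{lemma}\label{lem:free}
Let $X$ be a maximal $\Gamma$-manifold and $P\subset X$ a closed oriented invariant submanifold. Suppose that $\Gamma$ acts freely on $P$ and preserves its orientation. Then $[P]=0$ in $H_*(X)$.
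\end{lemma}

\begin{proof}
Every class $\beta\in H^*(X)$ extends to $H^*_\Gamma(X)$, so $\beta|_P$ is pulled back from $P/\Gamma$. The projection $P\to P/\Gamma$ has degree $p$. Hence $\beta([P])=0$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\iota:E'\to E$ be an equivariant linear injection. Let $Z'\subset E'$ and $Z\subset E$ be closed invariant subsets with $\iota(Z')\subset Z$, where $Z$ is maximal. Suppose that $\zeta\in\BM(Z')$ has an equivariant lift and $\iota_*\zeta\ne0$. Then the map $\iota^\Gamma_*:\BM(Z'^\Gamma)\to\BM(Z^\Gamma)$ is nonzero.
\end{lemma}

\begin{proof}
Write $E=E'\oplus W$. Up to sign, $\iota_*$ is the cross product with the Thom class of $W$, followed by enlargement of the support to $Z$. So a lift $\tilde\zeta$ and the equivariant Thom class give a lift of $\iota_*\zeta$. This lift is nonzero, hence so is its restriction to $(E^\Gamma,E^\Gamma\setminus Z^\Gamma)$.

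The equivariant Thom class of $W$ restricts to the Thom class of $W^\Gamma$ times the Euler class of $W/W^\Gamma$. The restriction in question is therefore a multiple of $(\iota_*^\Gamma\otimes\id)(\tilde\zeta|_{E'^\Gamma})$ in $\BM(Z^\Gamma)\otimes H^*(B\Gamma)$. Thus $\iota^\Gamma_*\ne0$.
\end{proof}

For a word $u$ let $u^p=(u,\dots,u)$ be its $p$-fold repetition. The group $\Gamma$ permutes the blocks of $E_{u^p}$ cyclically and preserves $F_{u^p}$. The fixed subspace is $E_u$, and $F_{u^p}$ restricts to $pF_u$ there. Consequently
\begin{equation}\label{eq:smith}
b(t)\ge b(t/p),\qquad\text{and hence}\qquad b(t)\ge1,\qquad t\in\R .
\end{equation}
We call a time $t$ {\bf maximal} if $b(s)=b(s/p)$ for all $s$ in a neighbourhood of $t$. If $u^p$ is a flow word of such a time $s$, then $Z_{u^p}$ is maximal. If moreover $u^p$ is regular and $u$ has length at least $2$, then $L_{u^p}$ is maximal too.

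The idea of playing the Smith inequality against an upper bound goes back to Shelukhin~\cite{Sh}. The next lemma is the version of~\cite{CGG1}, applied to positive and negative times together.

\begin{lemma}\label{lem:sat}
Let $R$ be the maximum of $b(t)+b(-t)$ over $t\notin\Sigma$, and let $I\subset(0,\infty)\setminus\Sigma$ be an open interval on which it is attained. Then for $j\ge1$ all times in $\pm p^jI$ are maximal. The function $b$ is constant on $p^jI$ and on $-p^jI$, and the two values add up to $R$.
\end{lemma}

\begin{proof}
The number $R$ is finite by Proposition~\ref{prop:bounded}. For $t\in p^jI\setminus\Sigma$, inequality~\eqref{eq:smith} gives
$$
R\ge b(t)+b(-t)\ge b(t/p)+b(-t/p)\ge\dots\ge b(t/p^j)+b(-t/p^j)=R .
$$
So $b(\pm t)=b(\pm t/p)=b(\pm t/p^j)$. These identities extend to $t\in\Sigma$ since $b$ is continuous from the right.
\end{proof}

\section{Preparation for the proof of the main result}\label{sec:prep}

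From now on $\gamma$ is a definite closed characteristic of period $a$.

\subsection{Cycles through $\gamma$}
Let $w$ be a flow word of length $m$ and time $ka$, $k\ne0$. For $z\in\gamma$ let $c_w(z)\in E_w$ be the critical point with $z_1=z$. The positive multiples of these points form a two-dimensional cone.

The linearized flow along $\gamma$ preserves the radial and the Reeb vector field. It is therefore the direct sum of the identity on a plane and the linearized flow on $\ker\alpha$. So the Hessian of $F_w$ at $c_w(z)$ has nullity $2$, and the cone is a Morse--Bott critical manifold.

The index theorem for generating families~\cite{RS,Ma} says that the number of nonpositive eigenvalues of the Hessian is $nm+\mu_+$. Here $\mu_+$ is the upper semicontinuous extension of the Conley--Zehnder index of the linearized flow, normalized to equal $n$ for a small positive definite Hamiltonian. In our case $\mu_+=1+\mu(\gamma^k)$. By~\eqref{eq:CZ} the number of nonpositive eigenvalues is
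\begin{equation}\label{eq:D}
D(w)=d(k)+n(m+1).
\end{equation}

\begin{lemma}\label{lem:orient}
The negative eigenspaces of the Hessians at the points $c_w(z)$ form an orientable bundle over $\gamma$.
\end{lemma}

\begin{proof}
The nullity is constant on the convex set of flow words of given length and time, and a zero letter adds a fixed nondegenerate form. So we may assume that $w$ consists of $m=2|k|m_0$ equal letters. The bundle of kernels is trivial, so we may consider the bundle of nonpositive eigenspaces instead.

The cyclic shift $h$ by $m_0$ letters acts on this bundle and covers the rotation of $\gamma$ by half a turn. Hence $h^2$ acts on the orientations of a fibre as the monodromy does. Since $h^2$ is orthogonal, its determinant on a fibre is $(-1)^c$, where $c$ is the codimension of its fixed subspace. That subspace is the nonpositive eigenspace for a word of length $2m_0$ and time $\pm a$. By~\eqref{eq:D}, $c=d(k)-d(\pm1)+n(m-2m_0)$, which is even.
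\end{proof}

We say that a class in $G_{d(k)}(w)=\BM_{D(w)}(Z_w)$ {\bf passes through} $c_w(z)$ if, in some neighbourhood of this point, it restricts to the fundamental class of a smooth $D(w)$-dimensional submanifold $N$ with $c_w(z)\in N\subset Z_w$.

\begin{lemma}\label{lem:nonzero}
A class which passes through some point $c_w(z)$ is nonzero.
\end{lemma}

\begin{proof}
Choose Morse--Bott coordinates $(v^0,v^-,v^+)$ centered at $c_w(z)$, with $F_w=|v^+|^2-|v^-|^2$. For small $\rho$ let $U=\{|v^0|<\rho,\ |v^-|<\rho,\ |v^+|<2\rho\}$. The projection which forgets $v^+$ maps $Z_w\cap U$ properly to an open cell of dimension $D(w)$. Since $F_w\le0$ on $N$, the tangent space of $N$ at the origin meets the $v^+$-subspace trivially. So for small $\rho$ the projection maps $N\cap U$ diffeomorphically onto the cell. It thus sends the restricted class to a generator.
\end{proof}

\begin{lemma}\label{lem:exist}
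Suppose that $p\nmid k$ and that the time $ka$ is maximal. Let $w=u^p$ be a flow word of time $ka$, where $u$ has length at least $2$. Then $G_{d(k)}(w)$ contains a class which passes through $c_w(z)$ for every $z\in\gamma$.
\end{lemma}

\begin{proof}
Let $C_\gamma$ be the circle in the unit sphere formed by the normalized points $c_w(z)$. A generator of $\Gamma$ acts on it as $\varphi^{ka/p}$ acts on $\gamma$. This action is free because $p\nmid k$.

Embed a small disc bundle of the negative eigenbundle into the sphere by $(c,v)\mapsto(c+v)/|c+v|$, and call the image $N$. By Lemma~\ref{lem:orient}, $N$ is a compact connected oriented manifold of dimension $D(w)-1$. The group $\Gamma$ acts freely on it, and preserves its orientation since $p$ is odd. We have $F_w\le0$ on $N$ and $F_w<0$ on $\partial N$.

Decrease all time steps of $u$ slightly, and let $w^-$ be the $p$-fold repetition of the result. Then $w^-$ is regular, $L_{w^-}$ is maximal, and $\partial N\subset L_{w^-}$. By Lemma~\ref{lem:free}, $\partial N$ bounds a chain $A$ in $L_{w^-}$. This chain avoids $C_\gamma$, since $F_w<0$ on $L_{w^-}$. The cone over the cycle $N-A$ represents the required class.
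\end{proof}

\subsection{Multiplying across action zero}
Put $\vartheta:=\min_j\min\{\theta_j,1-\theta_j\}$ and
$$
K_p:=\big\{k\in\Z\ :\ p\nmid k,\ \ 0<\{k\theta_j\}<\vartheta/p\ \text{ for all }j\big\}.
$$
For $k\in K_p$ we have $\lfloor(1\pm pk)\theta_j\rfloor=\pm p\lfloor k\theta_j\rfloor$. Therefore
\begin{equation}\label{eq:add}
d(1+pk)=d(1-pk)+2p\,d(k).
\end{equation}

\begin{proposition}\label{prop:cross}
Let $k\in K_p$ and $T=ka$. Suppose that the times $T$, $a-pT$ and $a+pT$ are maximal. Then the triple product
$$
G(a/p-T)\otimes G(T)\otimes G(T)\longrightarrow G(a/p+T)
$$
is nonzero.
\end{proposition}

\begin{proof}
Let $u$ be a flow word of odd length at least $3$ and time $a/p-T$. Then $u^p$ has time $(1-pk)a$, and Lemma~\ref{lem:exist} gives a class $\xi\in G(u^p)$ passing through all points $c_{u^p}(z)$. The same lemma gives a flow word $w$ of odd length and time $T$, and a class $e\in G(w)$ passing through all points $c_w(z)$.

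After each of the $p$ copies of $u$ in $u^p$ insert $(0,w)$, and after it a second $(0,w)$. The result is the flow word $\widehat w=(u\cdot w\cdot w)^p$, of time $(1+pk)a$. The insertion maps compose to a linear injection
$$
\iota:E_{u^p}\oplus(E_w\oplus E_w)^p\to E_{\widehat w},
$$
which sends $Z':=Z_{u^p}\times(Z_w\times Z_w)^p$ into $Z_{\widehat w}$. It is equivariant if $\Gamma$ permutes the factors $E_w\oplus E_w$ along with the copies of $u$. On fixed sets it is the map
$$
Z_u\times Z_w\times Z_w\longrightarrow Z_{u\cdot w\cdot w}
$$
which defines the triple product. The set $Z_{\widehat w}$ is maximal. By Lemma~\ref{lem:descent} and the K\"unneth formula, it remains to prove two facts about the class
$$
\zeta:=\xi\times(e\times e)^{\times p}\in\BM(Z').
$$

\emph{The class $\zeta$ has an equivariant lift.} The class $\xi$ has one because $Z_{u^p}$ is maximal. The class $(e\times e)^{\times p}$ has one, namely Steenrod's external $p$-th power of $e\times e$~\cite[Ch.~VII]{SE}. The cross product of the two lifts is a lift of $\zeta$.

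\emph{The class $\iota_*\zeta$ is nonzero.} Fix $z\in\gamma$ and put $z^{(i)}=\varphi^{i(a/p-T)}(z)\in\gamma$ for $i=1,\dots,p$. Take the point $c_{u^p}(z)$ in the first factor, and $c_w(z^{(i)})$ in both factors inserted after the $i$-th copy of $u$. Its image under $\iota$ is $c_{\widehat w}(z)$.

Near this point $\zeta$ is the fundamental class of a product of submanifolds, of dimension $D(u^p)+2pD(w)$. Each insertion adds the length of $w$ plus one to the length of the word. So this dimension equals $D(\widehat w)$, by~\eqref{eq:D} and~\eqref{eq:add}. Since $\iota$ is a closed embedding, $\iota_*\zeta$ passes through $c_{\widehat w}(z)$. It is nonzero by Lemma~\ref{lem:nonzero}.
\end{proof}

\subsection{Return times}
Let $\T$ be the closure of $\Z\theta$ in $(\R/\Z)^{n-1}$. The next lemma is the only place where definiteness is used.

\begin{lemma}\label{lem:torus}
The Lie algebra of $\T$ contains a vector $\nu$ with all $\nu_j\ge1$. Suppose that $p$ does not divide the number of components of $\T$. Then for each nonempty open set $O\subset\T$ and each residue class modulo $p$, the integers $k$ in this class with $k\theta\in O$ form a set with bounded gaps. In particular $K_p$ has bounded gaps.
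\end{lemma}

\begin{proof}
The Lie algebra is the annihilator of the rational subspace spanned by $\{m\in\Z^{n-1}:m\cdot\theta\in\Z\}$. This subspace meets the nonnegative orthant in a rational cone, which is $\{0\}$ by definiteness. Separating the subspace from the standard simplex gives $\nu$.

Under the assumption on $p$ we have $p\T=\T$, so translation by $p\theta$ is a minimal homeomorphism of $\T$. This gives the second claim. For the last one, take for $O$ a small neighbourhood of a small positive multiple of $\nu$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

The proof of Theorems~\ref{thm:rank} and~\ref{thm:main} has three steps.

\smallskip\noindent{\bf Step 1.} We find one pair of classes, at distant times of opposite sign, whose product is the unit. This gives Theorem~\ref{thm:rank}.

\noindent{\bf Step 2.} All times are then maximal, and we obtain such a pair for every $k\in K_p$.

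\noindent{\bf Step 3.} We write any $k$ with small $\delta_k$ as a difference of two elements of $K_p$, for a prime $p$ of size $1/\delta_k$.

\smallskip
Call an odd prime $p$ {\bf large} if it does not divide the number of components of $\T$ and $a/p<a_0/(2r+2)$.

\begin{proof}[Proof of Theorems~\ref{thm:rank} and~\ref{thm:main}]\

\noindent{\bf Step 1.} \emph{For large $p$ we have $b\equiv1$ over $\F_p$.}

Let $\eta=a/p$, and let $R$ and $I$ be as in Lemma~\ref{lem:sat}. Since $K_p$ has bounded gaps, there are $j\ge1$ and $k\in K_p$ such that $T=ka$ satisfies $[T-a,T+a]\subset p^jI$. Then $T$, $a-pT$ and $a+pT$ are maximal. By Proposition~\ref{prop:cross} there are classes $\xi\in G(\eta-T)$ and $e\in G(T)$ with $\xi e\ne0$ in $G(\eta)$.

By associativity and Lemma~\ref{lem:flow}(c), both compositions
\begin{gather*}
G(s)\xrightarrow{\ \cdot\,\xi\ }G(s+\eta-T)\xrightarrow{\ \cdot\,e\ }G(s+\eta),\\
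G(s)\xrightarrow{\ e\,\cdot\ }G(s+T)\xrightarrow{\ \xi\,\cdot\ }G(s+\eta)
\end{gather*}
are isomorphisms whenever $[s,s+\eta]\cap\Sigma=\emptyset$. An open interval of length $a_0$ contains at most $r$ points of $\Sigma$, so it contains such a segment $[s,s+\eta]$.

Choose the segment in $(T,T+a_0)$. The first composition and Lemma~\ref{lem:flow}(b) give $b(s)\le b(s+\eta-T)=1$. Choose it in $(-T,-T+a_0)$. The second composition gives $b(s)\le b(s+T)=1$. These two values of $s$ lie in $p^jI$ and $-p^jI$ respectively, so $R\le2$. With~\eqref{eq:smith} this yields $b=1$ outside $\Sigma$, and then everywhere by continuity from the right.

For a regular word the integral groups $G(w;\Z)$ are finitely generated. By the universal coefficient theorem $G(w;\Z_{(p)})$ is therefore free of rank one, and $G(w;\F_p)$ is its reduction. In particular $b\equiv1$ over $\Q$, which proves Theorem~\ref{thm:rank}. Products are defined over $\Z_{(p)}$, so a product which is nonzero over $\F_p$ is also nonzero over $\Q$.

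\medskip
From now on all the spaces $G(t)$ are lines, with generators $e_t$. Call a pair $(s,t)$ {\bf good} if $0\le s+t<a_0$ and $e_se_t\ne0$ over $\Q$.

\medskip\noindent{\bf Step 2.} \emph{For large $p$, $k\in K_p$ and $T=ka$, the pairs $(a/p-T,T)$ and $(T,a/p-T)$ are good.}

We work over $\F_p$ and write $\eta=a/p$. By Step~1 all times are maximal, so Proposition~\ref{prop:cross} gives $e_{\eta-T}e_Te_T\ne0$. In particular $\zeta:=e_{\eta-T}e_T$ is nonzero, which is the first claim. Since $\zeta e_T\ne0$, Lemma~\ref{lem:flow}(c) shows that the continuation map $G(T)\to G(T+\eta)$ is nonzero, and then that $e_T\zeta\neq0$. But $e_T\zeta=(e_Te_{\eta-T})e_T$, so $e_Te_{\eta-T}\ne0$.

\medskip\noindent{\bf Step 3.} \emph{Conclusion.}

Let $(s,t)$ be good, and let $s'\ge s$, $t'\ge t$ with $s'+t'<a_0$. Products commute with continuation maps, and $G(s+t)\to G(s'+t')$ is an isomorphism. Hence $(s',t')$ is good and $G(s)\to G(s')$ is nonzero.

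Next let $(s_1,t_1)$ and $(s_2,t_2)$ be good, with the sum of all four numbers less than $a_0$. By the previous observation and Lemma~\ref{lem:flow}(c) we have $e_{s_1}(e_{s_2}e_{t_2})e_{t_1}\ne0$. So $(s_1+s_2,t_2+t_1)$ is good.

The theorem is clear for $k=0$. Let $k\ne0$ and $\delta=\delta_k>0$. Let $\nu$ be as in Lemma~\ref{lem:torus} and put $\Lambda=\max_j\nu_j$. If $\delta$ is small enough, Bertrand's postulate provides a large prime $p$ with
$$
\frac{\vartheta}{8\Lambda\delta}\le p\le\frac{\vartheta}{4\Lambda\delta}.
$$
By Lemma~\ref{lem:torus} there is an integer $k_2\not\equiv0,-k \pmod p$ such that $k_2\theta$ lies within $\delta/2$ of $2\delta\nu$ in each coordinate. Put $k_1=k+k_2$. All the numbers $\{k_1\theta_j\}$ and $\{k_2\theta_j\}$ lie in $(0,4\Lambda\delta)$, so $k_1,k_2\in K_p$.

By Step~2 the pairs $(k_1a,\,a/p-k_1a)$ and $(a/p-k_2a,\,k_2a)$ are good. Hence so is $(ka+a/p,\,-ka+a/p)$, and so is $(ka+\eps,-ka+\eps)$ for $a/p\le\eps<a_0/2$. This proves Theorem~\ref{thm:main} for small $\delta_k$, with $C=8\Lambda a/\vartheta$. After increasing $C$ the statement is empty for all other $k$.
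\end{proof}

\subsection*{Applications}
Both remaining corollaries rest on the fact that the generator of $G(ka+\eps)$ does not survive a small local decrease of the Hamiltonian. Coefficients are rational.

\begin{proposition}\label{prop:bump}
There are constants $C_1,\eps_0>0$ with the following property. Let $C\delta_k\le\eps\le\eps_0$ with $\eps>0$, and let $w$ be a flow word of odd length and time $ka+\eps$. Let $B\le0$ be a letter with $\|d^2B\|\le\frac14$ and $\min_{|v|=1}B(v)<-C_1\eps$. Then the continuation map
$$
G\big((B)\cdot w\big)\longrightarrow G\big((0)\cdot w\big)\cong\Q
$$
is zero.
\end{proposition}

\begin{proof}
If $\eps_0$ is small, then for $0\le\eta\le3\eps_0$ the map $\varphi^\eta\circ\sigma_B$ is generated by a letter $B_\eta$. By~\eqref{eq:HJ} we have $0<\partial_\eta B_\eta\le C_2$ on the unit sphere, with $C_2$ independent of $B$. Put $C_1=3C_2$, and assume $3\eps_0<\min\{a_0,\tau_0\}$. By Sard's theorem there is $\eta\in[2\eps,3\eps]$ such that the word $(B_\eta)$ is regular. The function $B_\eta$ is negative somewhere, so $Z_{(B_\eta)}=\{B_\eta\ge0\}$ is a proper closed subset of $\R^{2n}$. Therefore $G_0((B_\eta))=0$.

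Let $w'$ be a flow word of odd length and time $\eta-ka-\eps$. The word $(B)\cdot w\cdot w'$ generates $\varphi^\eta\circ\sigma_B$. Without changing this map we can deform it to $(B,S_\eta,0,\dots,0)$, and then through $(B_{s\eta},S_{(1-s)\eta},0,\dots,0)$ to $(B_\eta,0,\dots,0)$. By Lemma~\ref{lem:inv}, $G_0((B)\cdot w\cdot w')=0$.

Suppose that the map in the statement is nonzero, hence onto. Multiply on the right by a generator of $G(w')$. The pair $(ka+\eps,\eta-ka-\eps)$ is good, so the continuation map
$$
G_0\big((B)\cdot w\cdot w'\big)\longrightarrow G_0\big((0)\cdot w\cdot w'\big)\cong\Q
$$
is onto. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rec}]
We may assume that $k\ne0$ and that $\delta_k$ is small. Choose $\eps\in[C\delta_k,2C\delta_k]$ with $t:=ka+\eps\notin\Sigma$, and a flow word $w$ of odd length and time $t$. For small $\rho$ let $K$ be the cone over $\{z'\in M:|z'-z|\le\rho\}$. There is a letter $B\le0$ supported in $K$ with $\|d^2B\|\le\frac14$ and $\min_{|v|=1}B\le-c\rho^2$, where $c>0$ depends only on $M$. Take $\rho^2=3CC_1\delta_k/c$, so that Proposition~\ref{prop:bump} applies.

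By Lemma~\ref{lem:inv}(a), one of the words $(sB)\cdot w$, $s\in[0,1]$, is not regular. So $\varphi^t\circ\sigma_{sB}$ has a nonzero fixed point. The map $\sigma_{sB}$ is the identity outside $K$ and preserves $K$. Since $t\notin\Sigma$, the fixed point lies in $K$. Hence $\varphi^t(K)\cap K\ne\{0\}$, and there is $z'\in M$ such that $z'$ and $\varphi^t(z')$ are both within $\rho$ of $z$. Finally $|\varphi^t(z')-\varphi^{ka}(z')|=O(\delta_k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closing}]
Extend $f$ to be constant along rays, and let $\varphi_s^t$ be the flow of $H_s=H/(1+sf)$. Radial projection identifies its restriction to $H_s^{-1}(1)$ with the Reeb flow of $(1+sf)\alpha$. Suppose that for no $s\in[0,1]$ does a closed orbit meet the support of $f$. Then $\varphi_s^t$ has no nonzero fixed point for $t\notin\Sigma$.

Since $\partial_sH_s\le0$, for $\tau>0$ the path $s\mapsto\varphi_s^\tau$ is generated by nonpositive Hamiltonians, which do not vanish identically. Fix a small $\tau>0$, and let $B^s$ be the letter of $\varphi^{-\tau}\circ\varphi_s^\tau$. By~\eqref{eq:HJ} the letters $B^s$ decrease from $B^0=0$ to a nonzero letter $B:=B^1$, and $\|d^2B\|\le\frac14$.

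Choose $k>0$ and $\eps\ge C\delta_k$ so small that Proposition~\ref{prop:bump} applies to $B$, with $t:=ka+\eps\notin\Sigma$. Let $w^s$ be a word of fixed odd length, consisting of $S_\tau$ followed by equal letters which together generate $\varphi_s^{t-\tau}$. These letters also decrease in $s$, and $w^0$ is a flow word of time $t$. The word $(B^s)\cdot w^s$ generates $\varphi_s^t$ and is thus regular for all $s$. By Lemma~\ref{lem:inv}(a) the composition
$$
G\big((B)\cdot w^1\big)\longrightarrow G\big((B)\cdot w^0\big)\longrightarrow G\big((0)\cdot w^0\big)\cong\Q
$$
is an isomorphism. This contradicts Proposition~\ref{prop:bump}.
\end{proof}

\noindent{\bf Remarks on the proof.}

1. Cycles through $\gamma$ cannot be multiplied directly to give the unit, because $d(k)+d(-k)=2-2n$. This is why we multiply from time $a-pT$ to time $a+pT$, which never lands on $0$. Passing to fixed sets then divides the intermediate time $a$ by $p$, and only the unit is left there.

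2. Nonvanishing products of iterates of an elliptic orbit were used in~\cite{CGG0} for Hamiltonian diffeomorphisms. The symmetric insertion in Proposition~\ref{prop:cross} is a finite dimensional analogue of the quantum Steenrod operations of~\cite{SW}.

\end{document}
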